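# Square-root cancellation fails in the three-dimensional prime geodesic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The error term $E(x)$ in the prime geodesic theorem for $\mathrm{PSL}_2(\mathbb Z[i])$ has been conjectured to be $O(x^{1+\varepsilon})$, essentially the square root of the main term. We disprove this. For every Bianchi group, and for an infinite family of closed arithmetic 3-manifolds, $E(x)/x^{5/4}$ is unbounded above and below, and its mean square is bounded away from zero. For the closed manifolds we also show that the remainder in Weyl's law is $\Omega(T/\log T)$. All results are unconditional.

## 1. Introduction

Let $\Gamma\subset \mathrm{SL}_2(\mathbb C)$ be a lattice containing $-1$. Put
$$\Psi(x)=\sum_{N(P)\le x}\log N(P_0),\qquad E(x)=\Psi(x)-\sum_{1<s_j\le 2}\frac{x^{s_j}}{s_j}.$$
Here $P$ runs over the hyperbolic and loxodromic conjugacy classes of $\Gamma/\pm1$, and $P_0$ is a primitive element in the centralizer of $P$. The Laplace eigenvalues on $\Gamma\backslash\mathbb H^3$ are $s_j(2-s_j)=1+r_j^2$. The leading term of $\Psi(x)$ is $x^2/2$.

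### Previous results

Sarnak [Sa] proved $E(x)\ll x^{5/3+\varepsilon}$. For the Picard group this was lowered to $13/8$ in [BCCFL], and Chatzakos, Cherubini and Laaksonen [CCL] obtained the exponent $3/2$ in square mean. For later upper bounds see [BBCL, Ka1] and the recent preprints [LQ, Ka2].

The best previous lower bound I know of is due to Nakasuji [Na]. It is $\Omega_\pm(x(\log\log x)^{1/3}/\log x)$ for the unweighted count of prime geodesics, which corresponds to the exponent $1$.

Whether $E(x)\ll x^{1+\varepsilon}$ was raised in [BCCFL, Remarks 1.5 and 3.1], where reasons for doubt were given. Kaneko [Ka1] states it as a conjectural bound for the Picard group and supports it numerically. Balog, Biró, Cherubini and Laaksonen [BBCL] observed that the Gauss circle problem enters the upper bounds in short intervals.

### New results

Let $K\subset\mathbb C$ be an imaginary quadratic field with discriminant $-D$ and ring of integers $\mathcal O$. We consider two types of groups.

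* **Type I.** $\Gamma=\mathrm{SL}_2(\mathcal O)$, with $K$ of any class number.
* **Type II.** $K$ has class number one, and $\mathfrak d$ is the product of a positive even number of distinct rational primes $p\ge5$ that are inert in $K$. The group $\Gamma$ is the norm-one group of a maximal order in the quaternion algebra over $K$ of discriminant $\mathfrak d$.

In type II, $\Gamma\backslash\mathbb H^3$ is a closed manifold. Indeed, an element of finite order has trace in $\{0,\pm1,\pm2\}$. Its characteristic polynomial splits over $K_{\mathfrak p}$ for $\mathfrak p\mid\mathfrak d$, where the algebra is a division algebra, so the element is $\pm1$. An example is $K=\mathbb Q(i)$, $\mathfrak d=(77)$.

**Theorem 1.** *For $\Gamma$ of type I or II,*
$$\limsup_{x\to\infty}\frac{E(x)}{x^{5/4}}=+\infty,\qquad \liminf_{x\to\infty}\frac{E(x)}{x^{5/4}}=-\infty,$$
*and for all large $Y$,*
$$\frac1Y\int_Y^{2Y}E(x)^2\,dx\gg Y^{5/2}.$$

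Thus the square-root bound fails by a power of $x$, even in square mean. I expect $5/4$ to be the true exponent, but no matching upper bound is claimed.

The next result is the three-dimensional analogue of Selberg's bound $\Omega(T^{1/2}/\log T)$ for arithmetic surfaces [He, Ch. 2, §18]. I know of no comparable earlier result in dimension three.

**Theorem 2.** *For $\Gamma$ of type II, let*
$$R(T)=\#\{j:0\le r_j\le T\}-\frac{\operatorname{vol}(\Gamma\backslash\mathbb H^3)}{6\pi^2}T^3 .$$
*Then for all large $T$,*
$$\frac1T\int_T^{2T}R(r)^2\,dr\gg \frac{T^2}{(\log T)^2}.$$

Both theorems come from computing the Fourier coefficients of
$$\Delta(\rho)=\rho^{-5/2}E(\rho^2).$$
Write $e(x)=e^{2\pi ix}$, $\nu=2/\sqrt D$ and $\psi(z)=e(\nu\operatorname{Im}z)$. The lattice $\mathcal O$ has covolume $1/\nu$ and is self-dual for the pairing $\psi(zw)$. For $\xi\in K$ let $\mathfrak q(\xi)=\{a\in\mathcal O:a\xi\in\mathcal O\}$ be its denominator. Let $b(\xi)$ be the average of $\psi(\xi\operatorname{tr}g)$ over $g\in\mathrm{SL}_2(\mathcal O/\mathfrak q(\xi))$.

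**Theorem 3.** *Let $\Gamma$ be of type I or II, and let $\alpha>0$. There is a number $A(\alpha)$ such that, for every $W\in C_c^\infty(0,\infty)$,*
$$\lim_{X\to\infty}\frac1X\int_0^\infty\Delta(\rho)W(\rho/X)e(-\alpha\rho)\,d\rho=A(\alpha)\int_0^\infty W(u)\,du .$$
*It vanishes unless $(\alpha/\nu)^2\in\mathbb Q$. In type I it is given by the absolutely convergent series*
$$A(\alpha)=\frac{e(-3/8)}{2\pi^2\alpha^{3/2}}\sum_{\xi\in K,\ \nu|\xi|=\alpha}b(\xi).$$

Up to a constant factor, the terms with $\xi\in\mathcal O$ are the Hardy–Voronoi coefficients of the circle problem for $\mathcal O$.

### Method

The key idea comes from [CCL]. There the problem is converted into a sum of diagonal Kloosterman sums $S(n,n;c)$ with an explicit Bessel weight, which oscillates in $\sqrt x$ with frequency proportional to $|n/c|$. Integration over $x$ separates the frequencies, and Weil's bound controls those that nearly coincide. In [CCL] this gives an upper bound. We use the same separation to isolate a single frequency, which gives a lower bound.

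Two further ingredients are needed.

1. We cannot afford the error caused by removing the harmonic weights from Kuznetsov's formula. We use instead an exact identity with a $K$-Bessel kernel (§2). It is a variant of Zagier's unfolding [Za] and of the Kuznetsov–Bykovskii formula (see [BBCL]).
2. Weil's bound for the nearby frequencies just fails to beat the main term. We save a power of a logarithm in the sum of their absolute values (§3), following an idea of Hooley [Ho] and Fouvry–Michel [FM].

**Conventions.** Gothic letters denote nonzero integral ideals unless stated otherwise, and $\varphi,\mu$ are the Euler and Möbius functions of $K$. Implied constants may depend on $\Gamma,\alpha,W,\varepsilon$. Distinct points of a fractional ideal $\mathfrak b$ are at least $(N\mathfrak b)^{1/2}$ apart, so
$$\#\{0\ne c\in\mathfrak b:|c|\le R\}\ll R^2/N\mathfrak b\qquad(R>0).\tag{1}$$

## 2. An exact formula for each trace

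For $t\in\mathcal O\setminus[-2,2]$ write $t=\lambda+\lambda^{-1}$ with $\rho_t:=|\lambda|>1$. An element of trace $t$ has norm $\rho_t^2$. Both $\rho_t$ and $|t^2-4|^{1/2}$ equal $|t|+O(1/|t|)$. Since $\lambda$ is a unit and $\mathcal O^\times$ is finite, $K(\lambda)/K$ is quadratic.

Let $\gamma\in\Gamma$ have trace $t$. Its centralizer $Z_\gamma$ in $\mathrm{SL}_2(\mathbb C)$ is conjugate to $\{\operatorname{diag}(z,z^{-1})\}$. Give it the measure $d\ell\,d\theta/2\pi$, where $z=e^{\ell/2+i\theta}$. Put $\Gamma_\gamma=\Gamma\cap Z_\gamma$ and
$$M(t)=\sum_{[\gamma],\ \operatorname{tr}\gamma=t}\operatorname{vol}(\Gamma_\gamma\backslash Z_\gamma),$$
the sum being over $\Gamma$-conjugacy classes. Write $M_0(t)$ for $M(t)$ in type I.

Each volume equals $\log N(P_0)/(2m_P)$, where $2m_P$ is the order of the torsion subgroup of $\Gamma_\gamma$. Each class $P$ of $\Gamma/\pm1$ lifts to two classes of $\Gamma$, so
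$$\sum_{\rho_t^2\le x}M(t)=\sum_{N(P)\le x}\frac{\log N(P_0)}{m_P}.\tag{2}$$

Define
$$\omega(t,\mathfrak m)=\#\{a\in(\mathcal O/\mathfrak m)^\times:a+a^{-1}\equiv t\},\qquad r(t,c)=\sum_{\mathfrak a^2\mathfrak m=(c)}\omega(t,\mathfrak m),$$
and
$$V(u)=2\big(yK_1(y)-K_0(y)\big),\qquad y=2\pi\nu u .$$
Put $U(u)=u^{-1/2}(1+u)^{-10}$. Then $u^kV^{(k)}(u)\ll_k U(u)$ for all $k\ge0$. From $\int_0^\infty y^2K_1(y)\,dy=2$ and $\int_0^\infty yK_0(y)\,dy=1$ we get
$$\nu\int_{\mathbb C}V(|z|)\,dz=\frac1{\pi\nu},\tag{3}$$
where $dz$ is area measure.

**Lemma 4.** *We have*
$$M_0(t)=\sum_{0\ne c\in\mathcal O}r(t,c)\,V\!\left(\frac{|c|}{|t^2-4|^{1/2}}\right).$$

*Proof.* For $g\in\mathrm{SL}_2(\mathbb C)$, the lattice $g^{-1}\mathcal O^2$ is self-dual for the pairing $\psi(\det(v,w))$. By Poisson summation, the series
$$\vartheta(y)=\sum_{v\in\mathcal O^2}\exp(-\pi\nu y\|g^{-1}v\|^2)$$
satisfies $\vartheta(y)=y^{-2}\vartheta(1/y)$. Hence $\vartheta(1)+\vartheta'(1)=0$, which says that
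$$\sum_{0\ne v\in\mathcal O^2}\Phi(g^{-1}v)=1,\qquad \Phi(v)=(\pi\nu\|v\|^2-1)e^{-\pi\nu\|v\|^2}.\tag{4}$$

Write $\gamma=g\operatorname{diag}(\lambda,\lambda^{-1})g^{-1}$. Apply (4) to $hg$ and integrate over $h$ in the compact group $\Gamma_\gamma\backslash Z_\gamma$. Since $K[\gamma]$ is a field, $\Gamma_\gamma$ acts freely on $\mathcal O^2\setminus\{0\}$. Unfolding gives
$$M_0(t)=\sum_{(\gamma,v)}\int_{Z_\gamma}\Phi(g^{-1}h^{-1}v)\,dh,$$
where the sum is over $\Gamma$-orbits of pairs with $\operatorname{tr}\gamma=t$ and $v\ne0$.

Put $c=\det(v,\gamma v)\ne0$ and $g^{-1}v=(v_1,v_2)^{\mathsf T}$. Then $|v_1v_2|=|c|/|t^2-4|^{1/2}$. After a shift of $\ell$ we have $\|g^{-1}h^{-1}v\|^2=2|v_1v_2|\cosh\ell$. With $y=2\pi\nu|v_1v_2|$, the integral is
$$\int_{\mathbb R}(y\cosh\ell-1)e^{-y\cosh\ell}\,d\ell=V(|v_1v_2|).$$

It remains to count the orbits with a given $c$. The matrix $Q=(v\mid\gamma v)$ has determinant $c$ and satisfies $\gamma Q=QJ$, where $J=\begin{pmatrix}0&-1\\1&t\end{pmatrix}$. Taking the row lattice of $Q$ identifies the orbits with the $J$-stable $\mathcal O$-sublattices of $\mathcal O^2$ of index ideal $(c)$. Here we use that such a lattice has trivial Steinitz class, so it has a basis of determinant $c$.

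The module $\mathcal O^2$ with the action of $J$ is isomorphic to $\mathcal O[\lambda]$, so we are counting ideals of $\mathcal O[\lambda]$. Each is uniquely of the form $\mathfrak aI$, with $\mathcal O[\lambda]/I\simeq\mathcal O/\mathfrak m$ as an $\mathcal O$-module and $\mathfrak a^2\mathfrak m=(c)$. These $I$ are exactly the ideals $(\mathfrak m,\lambda-a)$ with $a^2-ta+1\equiv0\pmod{\mathfrak m}$. The count is therefore $r(t,c)$. ∎

We also need the crude bound
$$\sum_{c\ne0}r(t,c)U(|c|/|t|)\ll|t|^{2+\varepsilon},\qquad\text{whence}\qquad M_0(t)\ll|t|^{2+\varepsilon}.\tag{5}$$
To prove it, let $k=v_{\mathfrak p}(t^2-4)$. We claim that $\omega(t,\mathfrak p^j)\le2N\mathfrak p^{\min(j,k)}$. This is trivial for $j\le k$. For $j>k$, a solution $a$ has $v_{\mathfrak p}(2a-t)=k/2$. Any other solution $a+y$ satisfies $y(y+2a-t)\equiv0\pmod{\mathfrak p^j}$, so $y$ lies in one of two classes modulo $\mathfrak p^{j-k/2}$. This proves the claim.

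Hence $r(t,c)\ll|c|^\varepsilon N(\gcd(c,t^2-4))$. By (1), the sum of $r(t,c)$ over $0<|c|\le R$ is $O(R^{2+\varepsilon}|t|^\varepsilon)$, and (5) follows.

In type II we always have $m_P=1$. In type I, $m_P>1$ forces $K[\gamma]$ to contain a non-scalar root of unity of trace $0$ or $\pm1$. Then $m_P\le3$, and $\lambda$ is a unit in $K(i)$ or $K(\sqrt{-3})$. These fields have unit rank at most one, so only $O(\log x)$ traces in (2) are affected. Thus in both types
$$\Psi(x)=\sum_{\rho_t^2\le x}M(t)+O(x^{1+\varepsilon}).\tag{6}$$

## 3. Kloosterman sums in thin annuli

For $\xi\in K$ with denominator $\mathfrak q$, define the normalized diagonal Kloosterman sum
$$\kappa(\xi)=\frac1{\varphi(\mathfrak q)}\sum_{a\in(\mathcal O/\mathfrak q)^\times}\psi\big(\xi(a+a^{-1})\big).$$
It is real, even and $\mathcal O$-periodic. The average may equally be taken modulo any multiple of $\mathfrak q$. For coprime denominators, $\kappa(\xi_1+\xi_2)=\kappa(\xi_1)\kappa(\xi_2)$.

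In the definition of $b(\xi)$, replace $g$ by $g\begin{pmatrix}1&u\\0&1\end{pmatrix}$ and average over $u$. Only upper triangular $g$ survive, so
$$b(\xi)=\frac{\kappa(\xi)}{N\mathfrak q}\prod_{\mathfrak p\mid\mathfrak q}\Big(1+\frac1{N\mathfrak p}\Big)^{-1}.\tag{7}$$

Let $G$ be the multiplicative function with $G(\mathfrak p)=G(\mathfrak p^2)=4$ and $G(\mathfrak p^j)=N\mathfrak p^{j/2}$ for $j\ge3$. Then
$$|\kappa(\xi)|\le G(\mathfrak q)N\mathfrak q^{-1/2}.\tag{8}$$
For $\mathfrak q=\mathfrak p$ this follows from Weil's bound. For $\mathfrak q=\mathfrak p^2$, replace $a$ by $a(1+y)$ and average over $y\in\mathfrak p$. Only $a\equiv\pm1\pmod{\mathfrak p}$ survive, so $|\kappa(\xi)|\le2/(N\mathfrak p-1)$. For higher powers, (8) is trivial.

Define
$$\tilde G(\mathfrak r)=N\mathfrak r^{-1/2}\sum_{\eta\in K/\mathcal O,\ \mathfrak q(\eta)=\mathfrak r}|\kappa(\eta)|.$$
This function is multiplicative and satisfies $\tilde G\le G$.

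**Lemma 5.** *If $N\mathfrak p=p$ is a sufficiently large rational prime, then $\tilde G(\mathfrak p)\le95/96$.*

*Proof.* Let $x_k=p^{-1/2}|S(k,k;p)|=p^{-1/2}|S(1,k^2;p)|$, where $S$ is the classical Kloosterman sum. Then $\tilde G(\mathfrak p)$ is the mean of $x_k$ over $k\in\mathbb F_p^\times$. By orthogonality,
$$\sum_{k\ne0}|S(k,k;p)|^2=p(2p-4)-(p-1)^2,$$
so the mean of $x_k^2$ is at most $1$.

By Katz's theorem [Kz, Ch. 13], the numbers $p^{-1/2}S(1,m;p)$ with $m\in\mathbb F_p^\times$ become equidistributed as $p\to\infty$ for the density $\sqrt{4-x^2}/2\pi$ on $[-2,2]$. The set where $\big||x|-1\big|\le1/4$ has mass at most $1/\pi<1/3$. Since $k\mapsto k^2$ is two-to-one, at least a third of the $k$ have $|x_k-1|>1/4$ when $p$ is large. Hence
$$2-2\tilde G(\mathfrak p)\ge\operatorname{mean}\,(x_k-1)^2\ge1/48 .\qquad∎$$

**Lemma 6.** *Uniformly for $Y\ge2$, $\beta\in\mathbb C$ and $0\le R_1\le R_2$,*
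$$\sum_{\substack{\xi\in K,\ Y<N\mathfrak q(\xi)\le2Y\\ R_1\le|\xi-\beta|\le R_2}}|\kappa(\xi)|\ll(R_2^2-R_1^2)\frac{Y^{3/2}}{(\log Y)^{1/100}}+(1+R_2)Y^{12/13}.$$

*Proof.* We use two standard results.

(a) By the classical bound in the circle problem, an open or closed disc of radius $R$ contains
$$\pi\nu R^2/N\mathfrak b+O\big(1+(R^2/N\mathfrak b)^{1/3}\big)$$
points of a fractional ideal $\mathfrak b$, uniformly in the centre. The constant is uniform in $\mathfrak b$, because these lattices fall into finitely many similarity classes.

(b) If $f\ge0$ is multiplicative, $f(\mathfrak p)\le12$ and $f(\mathfrak p^j)\le G(\mathfrak p^j)N\mathfrak p^{j/10}$, then
$$\sum_{N\mathfrak q\le2Y}f(\mathfrak q)\ll\frac Y{\log Y}\exp\Big(\sum_{N\mathfrak p\le2Y}\frac{f(\mathfrak p)}{N\mathfrak p}\Big).$$
This follows from [HT, Theorem 01] applied to $F(n)=\sum_{N\mathfrak q=n}f(\mathfrak q)$. That theorem gives $\sum_{n\le x}F(n)\ll (x/\log x)\sum_{n\le x}F(n)/n$ for multiplicative $F\ge0$, provided that $F(p)\ll1$ and $\sum_p\sum_{j\ge2}F(p^j)p^{-j}\log p^j\ll1$. These conditions hold here, since $F(p)\le 24$, $F(p^2)\ll p^{1/5}$ and $F(p^j)\ll jp^{3j/5}$.

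Fix $\mathfrak q$ with $Y<N\mathfrak q\le2Y$, and a coprime factorization $\mathfrak q=\mathfrak r\mathfrak s$ with $N\mathfrak r\le Y^{1/8}$. Each $\xi$ with denominator $\mathfrak q$ lies in $\eta+\mathfrak s^{-1}$ for a unique $\eta\in K/\mathcal O$ with denominator $\mathfrak r$. It satisfies $|\kappa(\xi)|\le|\kappa(\eta)|G(\mathfrak s)N\mathfrak s^{-1/2}$. By (a), these $\xi$ contribute
$$\begin{aligned}&\ll\tilde G(\mathfrak r)N\mathfrak r^{1/2}\,G(\mathfrak s)N\mathfrak s^{-1/2}\Big((R_2^2-R_1^2)N\mathfrak s+(1+R_2)N\mathfrak s^{1/3}\Big)\\&\ll(R_2^2-R_1^2)Y^{1/2}\tilde G(\mathfrak r)G(\mathfrak s)+(1+R_2)Y^{-1/12}G(\mathfrak q).\end{aligned}$$
By (b), $\sum_{\mathfrak q} G(\mathfrak q)\ll Y(\log Y)^3$, so the second term is acceptable. It remains to choose the factorizations so that
$$\sum_{\mathfrak q}\tilde G(\mathfrak r)G(\mathfrak s)\ll Y(\log Y)^{-1/100}.\tag{9}$$

We may assume that $Y$ is large. Put $u=(\log\log Y)^2$ and $z=Y^{1/u}$. Let $\mathfrak q_z$ be the part of $\mathfrak q$ composed of primes of norm at most $z$.

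If $N\mathfrak q_z\le Y^{1/8}$, take $\mathfrak r=\mathfrak q_z$. Apply (b) to $f(\mathfrak q)=\tilde G(\mathfrak q_z)G(\mathfrak q/\mathfrak q_z)$. By Lemma 5 and Mertens' theorem for $K$, these $\mathfrak q$ contribute
$$\ll Y(\log Y)^{-1}(\log z)^{95/96}u^4\ll Y(\log Y)^{-1/100}.$$

Otherwise take $\mathfrak r=\mathcal O$. In this case $1\le e^{-u/8}(N\mathfrak q_z)^{1/\log z}$. Apply (b) to $f(\mathfrak q)=G(\mathfrak q)(N\mathfrak q_z)^{1/\log z}$, which has $f(\mathfrak p)\le4e<12$. These $\mathfrak q$ contribute $O(e^{-u/8}Y(\log Y)^{11})$. This proves (9). ∎

## 4. Isolating one frequency

The additive twist in the next statement is needed only for type II.

**Proposition 7.** *Fix $\alpha>0$ and $W\in C_c^\infty(0,\infty)$. For $\beta\in\mathbb C$ put*
$$\Sigma_\beta(X)=X^{-7/2}\sum_tM_0(t)\psi(-\beta t)W(\rho_t/X)e(-\alpha\rho_t).$$
*Then $\Sigma_\beta(X)\ll1$ for large $X$, uniformly in $\beta$. For each fixed $\beta$,*
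$$\lim_{X\to\infty}\Sigma_\beta(X)=\frac{e(-1/8)}{\pi\sqrt\alpha}\int_0^\infty W(u)u^{5/2}\,du\sum_{\xi\in K,\ \nu|\xi-\beta|=\alpha}b(\xi).$$
*The corresponding sum of $|b(\xi)|$ is bounded uniformly in $\beta$.*

*Proof.* The last assertion follows from (7) and Lemma 6 with $R_1=R_2=\alpha/\nu$.

**Step 1: Poisson summation.** Insert Lemma 4, and replace both $\rho_t$ and $|t^2-4|^{1/2}$ by $|t|$. Only $|t|\asymp X$ occur, and each term changes by $O(X^{-1}r(t,c)U(|c|/|t|))$. By (5),
$$X^{7/2}\Sigma_\beta(X)=\sum_{c\ne0}\sum_{t\in\mathcal O}r(t,c)\psi(-\beta t)F_c(|t|)+O(X^{3+\varepsilon}),$$
where $F_c(\rho)=V(|c|/\rho)W(\rho/X)e(-\alpha\rho)$. Orthogonality gives
$$\omega(t,\mathfrak m)=\frac{\varphi(\mathfrak m)}{N\mathfrak m}\sum_{\xi\in\mathfrak m^{-1}/\mathcal O}\kappa(\xi)\psi(\xi t).$$
Poisson summation in $t$ therefore yields
$$\Sigma_\beta(X)=X^{-7/2}\sum_{\xi\in K}\kappa(\xi)\sum_{c\ne0}\sigma(c,\mathfrak q(\xi))\,\widehat F_c(\nu|\xi-\beta|)+O(X^{-1/2+\varepsilon}),\tag{10}$$
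where
$$\sigma(c,\mathfrak q)=\sum_{\substack{\mathfrak a^2\mathfrak m=(c)\\ \mathfrak q\mid\mathfrak m}}\frac{\varphi(\mathfrak m)}{N\mathfrak m},\qquad\widehat F_c(s)=2\pi\nu\int_0^\infty F_c(\rho)J_0(2\pi s\rho)\rho\,d\rho .$$
The estimates below show that the double sum in (10) converges absolutely.

**Step 2: the size of one term.** For $y\ge1$ we have $J_0(2\pi y)=y^{-1/2}\sum_\pm e(\pm y)j_\pm(y)$, with
$$y^kj_\pm^{(k)}(y)\ll_k1,\qquad j_+(y)=\frac{e(-1/8)}{2\pi}+O(1/y).\tag{11}$$
The $k$-th derivative of $V(|c|/\rho)W(\rho/X)$ is $O_k(X^{-k}U(|c|/X))$. For $s\ge\alpha/2$, repeated integration by parts gives
$$\widehat F_c(s)\ll X^{3/2}U(|c|/X)(1+X|s-\alpha|)^{-10}.$$
The same bound holds for $0\le s<\alpha/2$. To see this, write $J_0(2\pi s\rho)$ as the average of $e(s\rho\cos\theta)$ over $\theta$, and integrate by parts in $\rho$.

By (1) and a dyadic decomposition,
$$\sum_{0\ne c\in\mathfrak b}U(|c|/X)\ll\frac{X^2}{N\mathfrak b}\Big(1+\frac{N\mathfrak b}{X^2}\Big)^{-4}.\tag{12}$$
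Apply this with $\mathfrak b=\mathfrak a^2\mathfrak q$ and sum over $\mathfrak a$. A single $\xi$ with denominator $\mathfrak q$ then contributes to (10)
$$\ll\frac{|\kappa(\xi)|}{N\mathfrak q}\Big(1+\frac{N\mathfrak q}{X^2}\Big)^{-4}\Big(1+X\big|\nu|\xi-\beta|-\alpha\big|\Big)^{-10}.\tag{13}$$

**Step 3: large denominators.** Divide the plane into the annuli $j\le X(\nu|\xi-\beta|-\alpha)<j+1$, with $j\in\mathbb Z$. Their radii satisfy $R_2\ll1+|j|$ and $R_2^2-R_1^2\ll(1+|j|)/X$. By Lemma 6, the sum of (13) over $Y<N\mathfrak q\le2Y$ is
$$\ll\Big(1+\frac Y{X^2}\Big)^{-4}\left(\frac{Y^{1/2}}{X(\log Y)^{1/100}}+Y^{-1/13}\right).$$
Summing dyadically, for any $Y_0\ge2$ the terms with $N\mathfrak q>Y_0$ contribute
$$\ll(\log X)^{-1/100}+Y_0^{-1/13},\tag{14}$$
uniformly in $\beta$. The range $Y\asymp X^2$ is where the logarithmic saving is essential.

**Step 4: small denominators.** The $\xi$ with $N\mathfrak q\le Y_0$ lie in a fixed lattice, and (13) is $O((1+|\xi-\beta|)^{-10})$. Taking $Y_0=2$ proves that $\Sigma_\beta(X)\ll1$.

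Now fix $\beta$ and $Y_0$. By dominated convergence, the terms with $\nu|\xi-\beta|\ne\alpha$ contribute $o(1)$. Finitely many $\xi$ remain, and for these (11) gives
$$\widehat F_c(\alpha)=\frac{\nu e(-1/8)}{\sqrt\alpha}\int_0^\infty V(|c|/\rho)W(\rho/X)\rho^{1/2}\,d\rho+O\big(X^{1/2}U(|c|/X)\big).$$
By (12), the error term contributes $O(1/X)$ to (10).

Since $\varphi(\mathfrak m)/N\mathfrak m=\sum_{\mathfrak e\mid\mathfrak m}\mu(\mathfrak e)/N\mathfrak e$, we have
$$\sum_{c\ne0}\sigma(c,\mathfrak q)V(|c|/\rho)=\sum_{\mathfrak a,\mathfrak e}\frac{\mu(\mathfrak e)}{N\mathfrak e}\sum_{0\ne c\in\mathfrak a^2(\mathfrak q\cap\mathfrak e)}V(|c|/\rho).$$
After division by $\rho^2$, each inner sum is a Riemann sum for the integral in (3). The logarithmic singularity at $0$ is harmless by (1), and (12) justifies passing to the limit term by term. Thus, as $\rho\to\infty$,
$$\frac1{\rho^2}\sum_{c\ne0}\sigma(c,\mathfrak q)V(|c|/\rho)\to\frac{\zeta_K(2)}{\pi\nu}\sum_{\mathfrak e}\frac{\mu(\mathfrak e)}{N\mathfrak e\,N(\mathfrak q\cap\mathfrak e)}=\frac1{\pi\nu N\mathfrak q}\prod_{\mathfrak p\mid\mathfrak q}\Big(1+\frac1{N\mathfrak p}\Big)^{-1}.$$
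By (7), each remaining $\xi$ contributes in the limit
$$\frac{e(-1/8)}{\pi\sqrt\alpha}\,b(\xi)\int_0^\infty W(u)u^{5/2}\,du .$$
Finally let $Y_0\to\infty$ and use (14). ∎

## 5. Closed manifolds and the proof of Theorem 3

**Lemma 8.** *In type II,*
$$M(t)=M_0(t)\sum_\beta a_\beta\psi(-\beta t),$$
*where $\beta$ runs over elements of $K$ whose denominator divides a power of $\mathfrak d$. The coefficients satisfy $\sum_\beta|a_\beta|<\infty$ and $a_\Gamma:=\sum_\beta a_\beta b(\beta)>0$.*

*Proof.* Let $\mathcal M$ be the maximal order. For the moment we also allow $\mathcal M=\mathrm M_2(\mathcal O)$, with $\mathfrak d=\mathcal O$. Let $L=K(\lambda)$, let $\chi$ be the character of $L/K$, and let $\mathfrak f_t$ be the conductor of $\mathcal O[\lambda]$. Elements of $\Gamma$ of trace $t$ correspond to optimal embeddings into $\mathcal M$ of the orders $S=\mathcal O+\mathfrak f\mathcal O_L$ with $\mathfrak f\mid\mathfrak f_t$.

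Since $K$ has class number one and no real place, Eichler's theorems [Vi, Ch. III, §5] give the following. First, $\operatorname{nrd}\mathcal M^\times=\mathcal O^\times$. Second, the number of $\mathcal M^\times$-classes of optimal embeddings of $S$ is $h(S)\prod_{\mathfrak p\mid\mathfrak d}(1-\chi(\mathfrak p))$ if $(\mathfrak f,\mathfrak d)=1$, and is zero otherwise.

Each such class splits into $[\mathcal O^\times:N_{L/K}S^\times]$ classes under $\Gamma$. The centralizer in $\Gamma$ is the group $S^1$ of units of relative norm one. We have
$$[\mathcal O^\times:N_{L/K}S^\times]\,[\mathcal O_L^1:S^1]=[\mathcal O^\times:N_{L/K}\mathcal O_L^\times]\,[\mathcal O_L^\times:S^\times],$$
and the class number formula for orders reads
$$h(S)[\mathcal O_L^\times:S^\times]=h(L)\,N\mathfrak f\prod_{\mathfrak p\mid\mathfrak f}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big).$$
Therefore
$$M(t)=c_L\prod_{\mathfrak p\mid\mathfrak d}(1-\chi(\mathfrak p))\sum_{\substack{\mathfrak f\mid\mathfrak f_t\\(\mathfrak f,\mathfrak d)=1}}N\mathfrak f\prod_{\mathfrak p\mid\mathfrak f}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big),$$
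where $c_L>0$ does not depend on the algebra.

Dividing by the same formula for $\mathrm M_2(\mathcal O)$ gives $M(t)=M_0(t)w(t)$. Here $w=\prod_{\mathfrak p\mid\mathfrak d}w_{\mathfrak p}$ and
$$w_{\mathfrak p}(t)=\frac{1-\chi(\mathfrak p)}{1+\big(1-\chi(\mathfrak p)/N\mathfrak p\big)\sum_{1\le j\le k/2}N\mathfrak p^j},\qquad k=v_{\mathfrak p}(t^2-4).$$
Write $\mathfrak p=(p)$. Then $\chi(\mathfrak p)$ is $0$ for odd $k$, and is the quadratic residue symbol of $p^{-k}(t^2-4)$ for even $k$. The formula thus defines $w_{\mathfrak p}\ge0$ on all of $\mathcal O_{\mathfrak p}$, if we set $w_{\mathfrak p}(\pm2)=0$.

The set $\{t:v_{\mathfrak p}(t^2-4)=k\}$ consists of at most $2N\mathfrak p$ classes modulo $\mathfrak p^{k+1}$. On each class, $w_{\mathfrak p}$ is constant and $O(N\mathfrak p^{-k/2})$. The Fourier coefficients of the indicator function of a residue class have absolute sum $1$. Hence $w$ has an absolutely convergent expansion $\sum a_\beta\psi(-\beta t)$ of the stated kind.

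By the definition of $b$, the number $a_\Gamma$ is the Haar average of $w(\operatorname{tr}g)$ over $\prod_{\mathfrak p\mid\mathfrak d}\mathrm{SL}_2(\mathcal O_{\mathfrak p})$. It is positive, because $w\ge0$, and $w(t)>0$ whenever $t^2-4$ is a non-residue modulo every $\mathfrak p\mid\mathfrak d$. ∎

In type I we use the same notation, with the single term $\beta=0$ and $a_0=a_\Gamma=1$. Put
$$C(\alpha)=\sum_\beta a_\beta\sum_{\xi\in K,\ \nu|\xi|=\alpha}b(\xi+\beta).$$
This vanishes unless $(\alpha/\nu)^2\in\mathbb Q$. In both types $M(t)\ll|t|^{2+\varepsilon}$. Proposition 7 and dominated convergence give
$$\lim_{X\to\infty}X^{-7/2}\sum_tM(t)W(\rho_t/X)e(-\alpha\rho_t)=\frac{e(-1/8)C(\alpha)}{\pi\sqrt\alpha}\int_0^\infty W(u)u^{5/2}\,du.\tag{15}$$

*Proof of Theorem 3.* Let $W_1(u)=u^{-5/2}W(u)$. The terms $x^{s_j}/s_j$ contribute $o(1)$, by repeated integration by parts. By (6), the expression in the theorem equals
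$$X^{-7/2}\sum_tM(t)\int_{\rho_t}^\infty W_1(\rho/X)e(-\alpha\rho)\,d\rho+o(1).$$
The integral vanishes unless $\rho_t\ll X$. Two integrations by parts show that it equals
$$\frac{W_1(\rho_t/X)e(-\alpha\rho_t)}{2\pi i\alpha}+O(1/X).$$
These errors contribute $O(X^{-1/2+\varepsilon})$ in total. Now (15) proves the theorem, with
$$A(\alpha)=\frac{e(-3/8)}{2\pi^2\alpha^{3/2}}\,C(\alpha).\qquad∎$$

## 6. Many coefficients are nonzero

**Lemma 9.** *There are finite sets $\mathcal F=\{\nu l\sqrt{m_1},\dots,\nu l\sqrt{m_k}\}$, with $l$ a positive integer and the $m_i$ distinct squarefree positive integers, for which $\sum_{\alpha\in\mathcal F}|A(\alpha)|$ is arbitrarily large.*

*Proof.* For an integer $n\ge1$ put $C_0(n)=\sum_{\xi\in K,\ |\xi|^2=n}b(\xi)$.

Suppose that $|\xi|^2=n$ and that $\xi$ has denominator $\mathfrak q$. For every $\mathfrak p$ we have $v_{\mathfrak p}(\xi)+v_{\bar{\mathfrak p}}(\xi)\ge0$. It follows that $(\mathfrak q,\bar{\mathfrak q})=1$ and $\xi\in\Lambda_{\mathfrak q}:=\bar{\mathfrak q}\mathfrak q^{-1}$. In particular only split primes divide $\mathfrak q$. Hence $b(\xi+\beta)=b(\xi)b(\beta)$ for every $\beta$ in Lemma 8, and so
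$$C(\nu\sqrt n)=a_\Gamma C_0(n).$$

Conversely, if $0\ne\xi\in\Lambda_{\mathfrak q}$, then $\xi\Lambda_{\mathfrak q}^{-1}$ is an integral ideal of norm $|\xi|^2$. So $|\xi|^2$ is an integer, and each value $n$ is taken $O(n^\varepsilon)$ times on $\Lambda_{\mathfrak q}$, uniformly in $\mathfrak q$. By (7) and (8), $|b(\xi)|\le G(\mathfrak q)N\mathfrak q^{-3/2}$ when $\xi$ has denominator $\mathfrak q$, and this bound is summable over $\mathfrak q$. Therefore $C_0(n)\ll n^\varepsilon$.

For $(\mathfrak q,\bar{\mathfrak q})=1$, each class of $\mathfrak q^{-1}/\mathcal O$ meets $\Lambda_{\mathfrak q}$ in exactly one coset of $\bar{\mathfrak q}$. Count the points of these cosets in a disc, using (1) for dominated convergence in $\mathfrak q$. This gives
$$\lim_{H\to\infty}\frac1H\sum_{n\le H}C_0(n)=\pi\nu\sum_{(\mathfrak q,\bar{\mathfrak q})=1}\tilde b(\mathfrak q),\qquad\tilde b(\mathfrak q)=\frac1{N\mathfrak q}\sum_{\xi\in K/\mathcal O,\ \mathfrak q(\xi)=\mathfrak q}b(\xi).$$
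The function $\tilde b$ is real and multiplicative, and the series converges absolutely. It equals
$$\prod_{p=\mathfrak p\bar{\mathfrak p}\ \text{split}}\Big(1+\sum_{j\ge1}\big(\tilde b(\mathfrak p^j)+\tilde b(\bar{\mathfrak p}^j)\big)\Big).$$
The trivial bound $|\kappa|\le1$ gives $|\tilde b(\mathfrak p^j)|\le p^{-j}(p-1)/(p+1)$. Each factor is thus at least $1-2/(p+1)>0$, and the product is positive. Consequently $\sum_{n\le H}|C_0(n)|\gg H$ for large $H$.

Write $n=l^2m$ with $m$ squarefree. The terms with $l>H^{1/10}$ contribute $O(H^{9/10+\varepsilon})$. So for some $l\le H^{1/10}$,
$$\sum_{m\le H/l^2,\ m\ \text{squarefree}}|C_0(l^2m)|\gg H^{9/10}.$$
For the corresponding set $\mathcal F$ we get $\sum_{\alpha\in\mathcal F}|A(\alpha)|\gg H^{9/10-3/4}$, which tends to infinity. ∎

## 7. Proof of Theorem 1

Fix a smooth $W\ge0$ supported in $(1,\sqrt2)$, with integral $1$.

**The square mean.** By Lemma 9, $A(\alpha)\ne0$ for some $\alpha$. Theorem 3 and the Cauchy–Schwarz inequality give $\int_X^{\sqrt2X}\Delta(\rho)^2\,d\rho\gg X$ for all large $X$. Substituting $x=\rho^2$ and $Y=X^2$ gives the stated bound.

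**Unboundedness in both directions.** This parallels Ingham's theorem on the circle problem [In]. We argue with a Riesz product.

We need one standard property of the Selberg zeta function (see [EGM, Ch. 5] and [Fr]). Its logarithmic derivative
$$\sum_t\frac{M(t)}{|t^2-4|}\,\rho_t^{2-2s}\qquad(\operatorname{Re}s>2)$$
continues meromorphically to $\operatorname{Re}s>1$. Its only poles there are simple poles at the $s_j$, with residues equal to the multiplicities. Since $|t^2-4|=\rho_t^2+O(1)$, this and (6) show that $\int_1^\infty E(x)x^{-1-s}\,dx$ continues holomorphically to $\operatorname{Re}s>1$.

Suppose that for one choice of sign there is a constant $B$ such that $f(\rho):=B\pm\Delta(\rho)\ge0$ for all $\rho\ge1$. The integral $\int_1^\infty f(\rho)\rho^{-1-s}\,d\rho$ continues to $\operatorname{Re}s>-1/2$, with at most a simple pole at $s=0$. By Landau's theorem on nonnegative integrands, it converges for $s>0$ and is $O(1/s)$ as $s\to0^+$.

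Put $I(X)=X^{-1}\int f(\rho)W(\rho/X)\,d\rho$. Then $\int_1^\infty I(X)X^{-1-s}\,dX\ll1/s$ as $s\to0^+$. Hence there is a sequence $X_k\to\infty$ along which $I(X_k)$ tends to a finite limit $I_0$.

Take $\mathcal F$ as in Lemma 9, and form the nonnegative trigonometric polynomial
$$\Pi(\rho)=\prod_{\alpha\in\mathcal F}\big(1+\cos(2\pi\alpha\rho+\theta_\alpha)\big).$$
Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So a frequency of $\Pi$ involving two or more elements of $\mathcal F$ is nonzero, and is not of the form $\pm\nu\sqrt y$ with $y\in\mathbb Q$. By Theorem 3 and its complex conjugate, such frequencies contribute nothing to the following limit:
$$0\le\lim_{k\to\infty}\frac1{X_k}\int f(\rho)\Pi(\rho)W(\rho/X_k)\,d\rho=I_0\pm\sum_{\alpha\in\mathcal F}\operatorname{Re}\big(e^{-i\theta_\alpha}A(\alpha)\big).$$
A suitable choice of the phases $\theta_\alpha$ gives $\sum_{\alpha\in\mathcal F}|A(\alpha)|\le I_0$. Since $I_0$ does not depend on $\mathcal F$, this contradicts Lemma 9. So $\Delta$ is unbounded above and below. ∎

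## 8. Proof of Theorem 2

Let $g\in C_c^\infty(\mathbb R)$ be even, and put $h(r)=\int g(u)e^{iru}\,du$. The Selberg trace formula for the closed manifold $\Gamma\backslash\mathbb H^3$ [EGM, Ch. 5] reads
$$\sum_jh(r_j)-\frac{\operatorname{vol}(\Gamma\backslash\mathbb H^3)}{4\pi^2}\int_{\mathbb R}h(r)r^2\,dr=\sum_t\frac{M(t)}{|t^2-4|}\,g(2\log\rho_t).\tag{16}$$

Fix $\alpha$ with $C(\alpha)\ne0$, and a nonzero smooth $W\ge0$ supported in $[5/4,7/4]$. For large $T$ put $X=T/(\pi\alpha)$ and
$$g(u)=W(e^{|u|/2}/X)\,e(-\alpha e^{|u|/2}).$$
By (15) with the weight $u^{-2}W(u)$, the right side of (16) has absolute value $\gg T^{3/2}$.

On the spectral side,
$$h(r)=2\sum_\pm X^{\pm2ir}\int_0^\infty W(y)e^{-2iTy}y^{\pm2ir}\,\frac{dy}y .$$
For $r\ge0$ outside $[T,2T]$, the derivative $-2T\pm2r/y$ of the phase has size $\gg T+r$ on the support of $W$. Repeated integration by parts gives $h(r),h'(r)\ll(T+r)^{-10}$ there. It also shows that the finitely many imaginary $r_j$ contribute $O(1)$. Since $R(r)\ll1+r^3$, partial summation shows that the left side of (16) equals
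$$-\int_T^{2T}h'(r)R(r)\,dr+O(1).$$

By Plancherel's theorem, $\int|h'(r)|^2\,dr=2\pi\int u^2|g(u)|^2\,du\ll(\log T)^2$. The Cauchy–Schwarz inequality now gives
$$T^3\ll(\log T)^2\int_T^{2T}R(r)^2\,dr .\qquad∎$$

## References

[BBCL] A. Balog, A. Biró, G. Cherubini, N. Laaksonen, *Bykovskii-type theorem for the Picard manifold*, Int. Math. Res. Not. (2022); arXiv:1911.01800.

[BCCFL] O. Balkanova, D. Chatzakos, G. Cherubini, D. Frolenkov, N. Laaksonen, *Prime geodesic theorem in the 3-dimensional hyperbolic space*, Trans. Amer. Math. Soc. 372 (2019), 5355–5374.

[CCL] D. Chatzakos, G. Cherubini, N. Laaksonen, *Second moment of the prime geodesic theorem for* $\mathrm{PSL}(2,\mathbb Z[i])$, Math. Z. 300 (2022).

[EGM] J. Elstrodt, F. Grunewald, J. Mennicke, *Groups Acting on Hyperbolic Space*, Springer, 1998.

[FM] É. Fouvry, P. Michel, *Sommes de modules de sommes d'exponentielles*, Pacific J. Math. 209 (2003), 261–288.

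[Fr] J. S. Friedman, *The Selberg trace formula and Selberg zeta-function for cofinite Kleinian groups with finite-dimensional unitary representations*, Math. Z. 250 (2005).

[He] D. A. Hejhal, *The Selberg Trace Formula for* $\mathrm{PSL}(2,\mathbb R)$, Vol. I, Lecture Notes in Math. 548, Springer, 1976.

[Ho] C. Hooley, *On the distribution of the roots of polynomial congruences*, Mathematika 11 (1964).

[HT] R. R. Hall, G. Tenenbaum, *Divisors*, Cambridge Univ. Press, 1988.

[In] A. E. Ingham, *On two classical lattice point problems*, Proc. Cambridge Philos. Soc. 36 (1940).

[Ka1] I. Kaneko, *The prime geodesic theorem for* $\mathrm{PSL}_2(\mathbb Z[i])$ *and spectral exponential sums*, Algebra Number Theory 16 (2022); arXiv:1903.05111.

[Ka2] I. Kaneko, *The prime geodesic theorem for Bianchi orbifolds*, arXiv:2403.06626.

[Kz] N. M. Katz, *Gauss Sums, Kloosterman Sums, and Monodromy Groups*, Ann. of Math. Studies 116, Princeton Univ. Press, 1988.

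[LQ] C. Li, Z. Qi, *Mean Lindelöf hypothesis and prime geodesic theorem on Bianchi manifolds*, arXiv:2609.16181.

[Na] M. Nakasuji, *Prime geodesic theorem via the explicit formula of* $\Psi$ *for hyperbolic 3-manifolds*, Proc. Japan Acad. Ser. A 77 (2001), 130–133.

[Sa] P. Sarnak, *The arithmetic and geometry of some hyperbolic three-manifolds*, Acta Math. 151 (1983).

[Vi] M.-F. Vignéras, *Arithmétique des algèbres de quaternions*, Lecture Notes in Math. 800, Springer, 1980.

[Za] D. Zagier, *Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields*, in Lecture Notes in Math. 627, Springer, 1977.
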